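\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newenvironment{Proofc}[1]{\smallskip\par\noindent\textsc{#1}\quad}{\hfill$\Box$\bigskip\par}
\newenvironment{Remc}[1]{\smallskip\par\noindent\textsc{#1}\quad}{\smallskip\par}

\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\Ho}{{\overline H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Continuous dependence of the correctors and the optimal order of convergence in the periodic homogenization of forced mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
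\maketitle

\begin{abstract}
We study the periodic homogenization of the level set equation of forced mean curvature flow, assuming only that the cell problems have bounded solutions and positive ergodic constants. This covers the condition of Lions and Souganidis in every dimension, and every positive Lipschitz forcing in the plane. We prove that there is a Lipschitz corrector, unique among the continuous ones, which depends on the slope with modulus $s|\log s|^{1/2}$. The fronts are allowed to develop singularities.

We then use this estimate to bound the homogenization error by $C(\e|\log\e|)^{1/2}$. The best previous bound was $C\e^{1/8}$, under the Lions--Souganidis condition. The exponent $1/2$ cannot be improved, even for smooth positive forcings that depend on one variable.
\end{abstract}

\begin{description}
\item[{\bf MSC 2020}:] 35B27, 35B30, 35K93, 53E10, 49L25.
\item[{\bf Keywords}:] Forced mean curvature flow, continuous dependence estimates, cell problems, viscosity solutions, homogenization, rate of convergence.
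\end{description}

\section{Introduction}\label{intro}

We are concerned with fronts that move by mean curvature plus a periodic forcing. We first estimate how the solution of the cell problem depends on the direction of propagation. From this estimate we then obtain the order of convergence in the homogenization limit.

\vskip2mm

In the level set formulation, with $n\ge2$, the motion is described by
\begin{equation}\label{homog}
\partial_tu^\e-\e\tr\left(A(Du^\e)D^2u^\e\right)+H\left(\frac x\e,Du^\e\right)=0\quad\text{in }\R^n\times(0,\infty),\qquad u^\e(\cdot,0)=u_0,
\end{equation}
where $A(\xi):=I-\xi\otimes\xi/|\xi|^2$ and $H(y,\xi)$ is periodic in $y$ and positively $1$-homogeneous in $\xi$. In the model case $H(y,\xi)=c(y)|\xi|$, the normal velocity of each level set is $c(x/\e)$ minus $\e$ times its mean curvature. For $p\in\R^n$, the {\it cell problem} asks for a constant $\Ho(p)$ and a periodic function $v$, the {\it corrector}, such that
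\begin{equation}\label{cell}
-\tr\left(A(p+Dv)D^2v\right)+H(y,p+Dv)=\Ho(p)\qquad\text{in }\R^n .
\end{equation}
When $\Ho(p)>0$, the function $(p\cdot y+v(y))/\Ho(p)$ is the arrival time of a pulsating front. The {\it effective problem} is
\begin{equation}\label{eff}
\partial_tu+\Ho(Du)=0\quad\text{in }\R^n\times(0,\infty),\qquad u(\cdot,0)=u_0 .
\end{equation}

For the model case, Lions and Souganidis~\cite{LS} constructed Lipschitz correctors under the condition
\begin{equation}\label{LS}
\operatorname*{ess\,inf}\left(c^2-(n-1)|Dc|\right)>0 .
\end{equation}
Caffarelli and Monneau~\cite{CM} proved that, for $n=2$, bounded (possibly discontinuous) correctors exist and homogenization holds for every positive Lipschitz $c$. They also showed that positivity is not enough for $n\ge3$; see also~\cite{CLS,GK}. For small forcings the pulsating fronts are graphs, and their existence and uniqueness are due to Dirr, Karali and Yip~\cite{DKY}. Random media are treated in~\cite{AC,Fe}.

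Less is known about the size of $u^\e-u$. Assuming~\eqref{LS}, Jang~\cite{J2} obtained the rate $\e^{1/8}$ by the method of approximate correctors of~\cite{CI}. He obtained the rate $\e^{1/2}$ in the special case of graphs in a laminated medium~\cite{J1}, where the equation is uniformly parabolic and no singularities occur. To our knowledge the correct exponent for~\eqref{homog} has remained open, and no rate for general initial data was available in the setting of~\cite{CM}.

\vskip2mm

Our strategy comes from Marchi's paper~\cite{Ma} on uniformly elliptic Bellman equations. There the strong maximum principle yields a Lipschitz dependence of the corrector on the parameters, uniformly in the discount. This makes it possible to use exact correctors, frozen at a maximum point, in the perturbed test function method of~\cite{Ev}. Lipschitz dependence of exact correctors is also the basis of the optimal rate $\e^{1/2}$ found by Qian, Sprekeler, Tran and Yu~\cite{QSTY} for viscous Hamilton--Jacobi equations.

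Two obstacles appear for~\eqref{cell}. First, the equation diffuses only along the level sets, which can pinch off or collide, so the elliptic Harnack inequality is not available. We replace it by Lemma~\ref{l:smp}, a quantitative strong maximum principle that needs no regularity theory for the fronts. Its proof combines Huisken's monotonicity formula~\cite{Hu} with the Hodge decomposition on the torus. Second, $A$ is singular at the origin, so a small change of the gradient can change the equation by a large amount. We compensate for this with the gain that the condition $\Ho(p)\neq0$ gives at small gradients (Lemmas~\ref{l:lin} and~\ref{l:test}).

\vskip2mm

To sum up, we prove three results for media with bounded correctors and positive effective speed. Theorem~\ref{thm:cde} states that there is a unique normalized continuous corrector, that it is Lipschitz in $y$, and that it has the modulus $s|\log s|^{1/2}$ in $p$. Theorem~\ref{thm:hom} states that, for bounded Lipschitz $u_0$ and $\e\le1/2$,
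\[
|u^\e(x,t)-u(x,t)|\le C(1+t)\,\e^{1/2}|\log\e|^{1/2}.
\]
Theorem~\ref{thm:opt} states that no exponent larger than $1/2$ is valid in this class, even in the model case with $c=c(y_1)$ smooth and positive. The optimal exponent is therefore $1/2$. We do not know whether the logarithm can be removed, or whether a larger exponent holds in the smaller class~\eqref{LS}.

\vskip2mm

The plan is the following. After fixing the notation, we study the cell problem in Section~\ref{sect:cde}. The error estimate is proved in Section~\ref{sect:rate} and its optimality in Section~\ref{sect:opt}.

\vskip5mm

\textbf{Notations: } Periodic means $\Z^n$-periodic, and integrals without a domain are taken over the torus $\R^n/\Z^n$. We write $\osc v:=\max v-\min v$ and $s_+:=\max\{s,0\}$. For $s>0$ we set
\[
\Lambda(s):=\left(\log(\mathrm e+1/s)\right)^{1/2},\qquad\omega(s):=s\Lambda(s),\qquad\omega(0):=0 .
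\]
The function $\Lambda\ge1$ is decreasing, and $\omega'\ge\Lambda/2$.

Equations containing $A$ are understood in the viscosity sense of~\cite{ES}: when the argument of $A$ vanishes, the inequality is required with some matrix $I-e\otimes e$, $|e|\le1$, in place of $A$. This is equivalent to the definition by semicontinuous envelopes (see~\cite{BG}). Subsolutions are upper semicontinuous and supersolutions are lower semicontinuous.

\section{Continuous dependence estimates for the cell problem}\label{sect:cde}

Our standing hypotheses are the following, for some constant $K\ge1$:
\begin{itemize}
\item[(A1)] $H$ is periodic in $y$, positively $1$-homogeneous in $\xi$, and
\[|H(y,\xi)-H(y',\xi')|\le K\left(|\xi-\xi'|+|\xi||y-y'|\right)\qquad\forall y,y',\xi,\xi'\in\R^n;\]
\item[(A2)] for every unit vector $p$ there is a constant $\Ho(p)\ge1/K$ for which~\eqref{cell} has a subsolution $\chi^-$ and a supersolution $\chi^+$ with $|\chi^\pm|\le K$.
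\end{itemize}
We may take $\chi^\pm$ periodic, by passing to the semicontinuous envelopes of the supremum, respectively the infimum, of their integer translates. Testing at a minimum of $\chi^+$ gives $\Ho(p)\le K$. We extend $\Ho$ to $\R^n$ by positive $1$-homogeneity.

Let $H=c(y)|\xi|$ with $c$ periodic, Lipschitz and positive. If~\eqref{LS} holds~\cite{LS}, or if $n=2$~\cite{CM}, then for every unit vector $p$ problem~\eqref{cell} has a periodic solution whose oscillation is bounded independently of $p$. Testing at a maximum gives $\Ho(p)\ge\min c$. Hence $(A1)$-$(A2)$ hold in both cases.

\vskip2mm

We approximate~\eqref{cell} by the regularization of~\cite{ES}, together with a discount that acts as an additional forcing. For $\s\in(0,1]$, let $H_\s$ be the convolution of $H$, in both variables, with a standard mollifier of radius $\s$. Consider
\begin{equation}\label{R}\tag{R}
\la(v-f)W-\tr(aD^2v)+H_\s(y,\xi)=h\qquad\text{in }\R^n,
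\end{equation}
where
\[
\xi:=p+Dv,\qquad W:=(\s^2+|\xi|^2)^{1/2},\qquad\nu:=\xi/W,\qquad a:=I-\nu\otimes\nu .
\]
Here $|p|=1$, $\la\in[0,1]$, $h$ is a constant, and $f$ is a smooth periodic function with $\la\|Df\|_\infty\le1$. By $(A1)$ and Euler's identity,
\begin{equation}\label{Hs}
\begin{gathered}
|H_\s|,\ |D_yH_\s|\le2KW,\qquad|D_\xi H_\s|\le K,\\
|H_\s-\xi\cdot D_\xi H_\s|\le K\s,\qquad|\partial_\s H_\s|\le K(1+2W).
\end{gathered}
\end{equation}
Set $N:=10K$. A smooth periodic solution $(v,h)$ of~\eqref{R} is called {\it admissible} if
\begin{equation}\label{adm}
1/N\le h\le N,\qquad\la\|v-f\|_\infty\le N,\qquad\osc v\le N .
\end{equation}
In this Section the constants $C$ depend only on $n$ and $K$, unless we say otherwise. The next statement provides admissible solutions. Its proof is postponed to the end of the Section.

\begin{Proposition}\label{p:ex}
There is $\s_0=\s_0(n,K)\in(0,1]$ with the following property. Let $|p|=1$, let $\kappa\in(0,K]$, and let $f$ be smooth and periodic with $\|f\|_\infty\le K$. Assume that~\eqref{cell} has a periodic subsolution $\chi^-$ and a periodic supersolution $\chi^+$ with $|\chi^\pm-f|\le\kappa$. Then, for every $\s\in(0,\s_0]$, problem~\eqref{R} with $\la=0$ has an admissible solution such that
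\[
\|v-f\|_\infty\le2\kappa+C\omega(\s),\qquad|h-\Ho(p)|\le C\omega(\s).
\]
\end{Proposition}

Our main result on the cell problem is the following.

\begin{Theorem}\label{thm:cde}
Assume $(A1)$-$(A2)$. For every $p\ne0$, problem~\eqref{cell} has exactly one continuous periodic solution $v(\cdot;p)$ with $v(0;p)=0$. Set $v(\cdot;0):=0$. Then $\|Dv(\cdot;p)\|_\infty\le C|p|$ and
\[
\|v(\cdot;p)-v(\cdot;q)\|_\infty+|\Ho(p)-\Ho(q)|\le C_R\,\omega(|p-q|)\qquad\text{for }|p|,|q|\le R,
\]
where $C_R$ depends only on $n$, $K$ and $R$.
\end{Theorem}

The proof rests on estimates for~\eqref{R} whose constants do not depend on $\la$ and $\s$. Given a smooth solution, we write $\langle\zeta,\zeta'\rangle_a:=a\zeta\cdot\zeta'$ and $|\zeta|_a^2:=a\zeta\cdot\zeta$. We set
\[
\gamma:=\frac{H_\s}W+\la(v-f),\qquad b:=D_\xi H_\s-\frac{H_\s}W\,\nu,
\]
and we introduce the operators
\[
\cP g:=-\tr(aD^2g)+\gamma\,\nu\cdot Dg,\qquad Lg:=\cP g+b\cdot Dg+2\langle D\log W,Dg\rangle_a .
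\]
Since $DW=D^2v\,\nu$, the linearization with respect to $v$ of the left-hand side of~\eqref{R} is $L+\la W$. Equation~\eqref{R} can be written as
\begin{equation}\label{div}
\dv\nu=\frac{\tr(aD^2v)}W=\gamma-\frac hW .
\end{equation}
We shall use the elementary relations
\begin{equation}\label{elem}
a\ge\frac{\s^2}{W^2}I,\qquad a^{-1}=I+\frac{\xi\otimes\xi}{\s^2},\qquad|Dv|_a\le2,\qquad\nu\cdot Dv=W-\frac{\s^2}W-\nu\cdot p .
\end{equation}
The first inequality below is the Bernstein computation behind~\eqref{LS}.

\begin{Lemma}\label{l:pt}
Let $(v,h)$ be a smooth solution of~\eqref{R} satisfying the first two conditions in~\eqref{adm}. Then $|\gamma|\le12K$ and, with $c_0:=1/(2nN^2)$,
\begin{equation}\label{bern}
LW\le CW-c_0/W .
\end{equation}
If $\varphi>0$ is smooth and $L\varphi\ge-M\varphi$, then $\ell:=\log(\varphi/W)$ satisfies
\begin{equation}\label{log}
\cP\ell\ge\tfrac12|D\ell|_a^2-C-M .
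\end{equation}
\end{Lemma}
\begin{Proofc}{Proof of Lemma~\ref{l:pt}}
The bound on $\gamma$ follows from~\eqref{Hs}. Differentiating~\eqref{R} gives $L\xi_i=-\la W\partial_i(v-f)-\partial_{y_i}H_\s$. Hence, with $X:=D^2v$,
\[
LW=-\la W\,\nu\cdot D(v-f)-\nu\cdot D_yH_\s-\tr(aXaX)/W .
\]
We have $\la\,\nu\cdot D(v-f)\ge-2$ and $n\tr(aXaX)\ge(\tr aX)^2=(\gamma W-h)^2\ge h^2/2-\gamma^2W^2$. This proves~\eqref{bern}.

By the chain rule,
\[
\cP\ell+b\cdot D\ell=\frac{L\varphi}\varphi-\frac{LW}W+|D\ell|_a^2 .
\]
By~\eqref{Hs}, $|b|\le3K$ and $|b\cdot\xi|\le3K\s$. The formula for $a^{-1}$ then gives $|b\cdot\zeta|\le5K|\zeta|_a$ for all $\zeta$, and~\eqref{log} follows.
\end{Proofc}

In the next four lemmas $(v,h)$ is an admissible solution, and all functions are periodic and of class $C^2$. Point $(iii)$ below is a variant of Moser's logarithmic estimate~\cite{Mo}.

\begin{Lemma}\label{l:int}
The following properties hold.
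\begin{itemize}
\item[(i)] $\int W\le C$ and, for all $g$ and $\beta$,
\begin{equation}\label{ibp}
\int\beta W\,\cP g=\int W\langle Dg,D\beta\rangle_a-h\int g\,\nu\cdot D\beta+h\int g\beta\left(\frac hW-\gamma\right).
\end{equation}
\item[(ii)] If $g\ge0$ and $\cP g\le\delta$ for a constant $\delta\ge0$, then $\max g\le C\left(\delta+\int gW\right)$.
\item[(iii)] Let $\varphi>0$ be smooth with $L\varphi\ge-M\varphi$, and let $\delta\in(0,1)$. Then the function $g:=(W/\varphi)^\delta/\max(W/\varphi)^\delta$ satisfies, for some $C'=C'(n,K,M)$,
\begin{equation}\label{S}
0\le g\le C',\qquad\cP g\le C'\delta,\qquad\int W|Dg|_a^2\le C'\delta .
\end{equation}
\end{itemize}
\end{Lemma}
\begin{Proofc}{Proof of Lemma~\ref{l:int}}
$(i)$ By~\eqref{elem} and~\eqref{div},
\[\int W-2\le\int\nu\cdot Dv=\int(\max v-v)\dv\nu\le12KN.\]
Since $\dv(Wa)=-W\nu\dv\nu$, we have $W\cP g=-\dv(WaDg)+h\,\nu\cdot Dg$. Integrating by parts and using~\eqref{div}, we obtain~\eqref{ibp}.

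$(ii)$ Fix $y_0$ and set $U(y):=p\cdot(y-y_0)+v(y)-v(y_0)$. As in~\cite{ES,Il}, consider the translating graphs
\[
\Gamma_t:=\{(y,z)\in\R^{n+1}\mid U(y)+\s z=ht\}.
\]
Their unit normal is $\mathbf n=(\xi,\s)/W$, their area element is $W\s^{-1}dy$, and their mean curvature vector is $\mathbf H=-(\dv\nu)\mathbf n$. By~\eqref{div}, their normal velocity is $(h/W)\mathbf n=\mathbf H+\gamma\mathbf n$. For $t<0$ let
\[\rho:=(4\pi|t|)^{-n/2}\exp\left(-\frac{|y-y_0|^2+z^2}{4|t|}\right),\qquad Y:=\mathbf H-(\mathbf n\cdot D\log\rho)\,\mathbf n .\]
Regard $G:=g+\delta$ as a function on $\R^{n+1}$ that does not depend on $z$. The trace of $D^2G$ on the tangent space is $\tr_{\Gamma_t}D^2G=\tr(aD^2g)$. Huisken's computation~\cite{Hu} gives
\[
\frac d{dt}\int_{\Gamma_t}G\rho=\int_{\Gamma_t}\rho\,\cP g-\int_{\Gamma_t}G\rho\left(|Y|^2+\gamma\,\mathbf n\cdot Y\right).
\]
Indeed, one adds to the first variation formula the identity $\int_{\Gamma_t}(\dv_{\Gamma_t}F+\mathbf H\cdot F)=0$ for $F=GD\rho-\rho DG$, and one uses $\partial_t\rho+\tr_{\Gamma_t}D^2\rho=-(\mathbf n\cdot D\rho)^2/\rho$. These operations are legitimate because $v$ and $g$ are periodic and $\rho$ is a Gaussian.

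Since $\cP g\le G$ and $|Y|^2+\gamma\,\mathbf n\cdot Y\ge-\gamma^2/4$, the derivative is at most $C\int_{\Gamma_t}G\rho$. Moreover $\int_{\Gamma_t}G\rho\to G(y_0)$ as $t\to0^-$. Thus, for $t\in[-2,-1]$,
\[
G(y_0)\le C\int_{\R^n}GW\exp\left(-\frac{|y-y_0|^2}8\right)\frac1\s\exp\left(-\frac{(ht-U(y))^2}{8\s^2}\right)dy .
\]
The integral in $t$ of the last two factors is at most $C/h$. Integrating over $[-2,-1]$ and using periodicity, we get $G(y_0)\le C\int GW$. We conclude by $(i)$.

$(iii)$ We have $g=\exp(-\delta(\ell-\min\ell))\in(0,1]$. By~\eqref{log},
\[
\cP g\le-\delta g\,\cP\ell\le(C+M)\delta-\frac1{2\delta}|Dg|_a^2 .
\]
On the other hand,~\eqref{ibp} with $\beta=1$ gives $\int W\cP g\ge-C$. These two inequalities imply~\eqref{S}.
\end{Proofc}

\begin{Lemma}\label{l:grad}
We have $W\le C$.
\end{Lemma}
\begin{Proofc}{Proof of Lemma~\ref{l:grad}}
Apply Lemma~\ref{l:int}-$(iii)$ with $\varphi=1$, so that $g=(W/\max W)^\delta$. With $\beta=\max v-v$, relations~\eqref{ibp},~\eqref{S} and $|Dv|_a\le2$ give
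\[
h\int g\,\nu\cdot Dv\le\int\beta W\cP g+\int W\langle Dg,Dv\rangle_a+h\int g\beta\gamma\le C\sqrt\delta+C\int g .
\]
Now $\nu\cdot Dv\ge W-2$, and $\int g\le(C/\max W)^\delta$ by Jensen's inequality. Therefore Lemma~\ref{l:int}-$(ii)$ yields
\[
1=\max g\le C\sqrt\delta+C\,(C/\max W)^\delta .
\]
It suffices to fix $\delta$ so that $C\sqrt\delta\le1/2$.
\end{Proofc}

The next lemma plays the role that the strong maximum principle has in~\cite{Ma}.

\begin{Lemma}\label{l:smp}
Let $\s\le1/(48KN)$. Let $\varphi_1,\varphi_2$ be smooth and positive, with $L\varphi_i\ge-M\varphi_i$. Then there is a point $\bar y$ such that
\[
\varphi_i(\bar y)\le C\min(\varphi_i/W)\qquad\text{for both }i=1,2,
\]
where $C$ depends only on $n$, $K$ and $M$.
\end{Lemma}
\begin{Proofc}{Proof of Lemma~\ref{l:smp}}
Consider the linear functional $m(g):=\int g\,p\cdot\xi$. We claim that every $g$ satisfying~\eqref{S} verifies
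\begin{equation}\label{claim}
|\max g-m(g)|\le1/5,
\end{equation}
provided $\delta$ is small in terms of $n$, $K$ and $C'$.

The claim implies the lemma. Let $g_i$ be the function associated with $\varphi_i$ in Lemma~\ref{l:int}-$(iii)$, and fix $\delta$ so that~\eqref{claim} applies to $g_1$, $g_2$ and $g_1+g_2$. Since $\max g_i=1$ and $m$ is linear, we get $\max(g_1+g_2)\ge7/5$. At a maximum point $\bar y$ of the sum, both $g_i$ are at least $2/5$. This means that $\varphi_i(\bar y)\le(5/2)^{1/\delta}W(\bar y)\min(\varphi_i/W)$, and $W\le C$.

We now prove~\eqref{claim}, with constants that may depend on $C'$. Write $m=m(g)$; then $|m|\le C$. Decompose the bounded field $F:=(g-m)\xi$ as
\[
F=Q+DZ+S,
\]
where $Q:=\int F$, the function $Z$ is periodic with zero mean, and $S$ is divergence free with zero mean. We have $\|DZ\|_{L^2}\le C$. We also have $\|Z\|_\infty\le C$, because $\Delta Z=\dv F$ and the gradient of the Green function of the torus is integrable.

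The curl of $F$ is $Dg\wedge\xi$, and
\[|Dg\wedge\xi|^2=|\xi|^2|Dg|^2-(\xi\cdot Dg)^2\le W^2|Dg|_a^2 .\]
By Fourier series,~\eqref{S} and Lemma~\ref{l:grad}, it follows that $\|S\|_{L^2}\le C\sqrt\delta$. Next, $F\wedge\xi=0$, $\int DZ\wedge\xi=0$ and $\int\xi=p$, so that $Q\wedge p=-\int S\wedge\xi$. The definition of $m$ gives $Q\cdot p=0$. Hence $|Q|\le C\sqrt\delta$, and
\begin{equation}\label{hodge}
\|DZ-(g-m)\xi\|_{L^2}\le C\sqrt\delta .
\end{equation}

Suppose that~\eqref{claim} fails. If $\max g>m+1/5$, set $\tilde g:=(g-m-1/10)_+^3$ and $\iota:=1$. If $\max g<m-1/5$, set $\tilde g:=1$ and $\iota:=-1$. In both cases $\tilde g$ satisfies~\eqref{S} with a larger constant, $\max\tilde g\ge10^{-3}$, and $\iota(g-m)\ge1/10$ wherever $\tilde g>0$.

Apply~\eqref{ibp} to $\tilde g$ and $\beta:=\exp(-10\iota kZ)$, where $k>0$. By~\eqref{S} and~\eqref{hodge},
\[
\int\frac{\tilde g\beta}W\left(k|\xi|^2+h-\gamma W\right)\le C(k)\sqrt\delta .
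\]
By the assumption on $\s$, $\gamma W\le12K(|\xi|+\s)\le12K|\xi|+h/4$. We can therefore fix $k=k(K)$ so that the bracket is at least $h/2$. Since $W\le C$ and $\beta\ge1/C$, we obtain $\int\tilde gW\le C\sqrt\delta$. Lemma~\ref{l:int}-$(ii)$ now gives $10^{-3}\le C\sqrt\delta$, which is false for small $\delta$.
\end{Proofc}

We can now estimate the solutions of the linearized problem.

\begin{Lemma}\label{l:lin}
There is $\la_0=\la_0(n,K)\in(0,1]$ with the following property. Let $\la\le\la_0$ and $\s\le1/(48KN)$. Let $k\in\R$ and let $\psi$ be smooth, with $\psi(0)=0$ and
\[
|L\psi+\la W\psi-k|\le1+|D\log W|_a .
\]
Then $\|\psi\|_\infty+|k|\le C\Lambda(\s)$.
\end{Lemma}
\begin{Proofc}{Proof of Lemma~\ref{l:lin}}
Write $\Lambda=\Lambda(\s)$ and let $\Theta(s):=\int_\s^s(1+\log(r/\s))^{1/2}dr$. Then $\Theta'\Theta''=1/(2s)$, and $0\le\Theta(W),\Theta'(W)\le C\Lambda$ by Lemma~\ref{l:grad}. By~\eqref{bern} and the inequality between arithmetic and geometric means,
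\[
-L\,\Theta(W)\ge\frac{c_0\Theta'}W+\Theta''W^2|D\log W|_a^2-C\Lambda\ge\sqrt{2c_0}\,|D\log W|_a-C\Lambda .
\]
So the function $\Xi:=\Theta(W)/\sqrt{2c_0}$ satisfies
\[0\le\Xi\le C\Lambda,\qquad-L\Xi\ge|D\log W|_a-C\Lambda .\]

At a minimum point of $\psi-\Xi$ we have $\psi\le C\Lambda$, because $\psi(0)=0$. At that point we also have $0\ge L(\psi-\Xi)\ge k-\la W\psi-C\Lambda$. Hence $k\le C\Lambda$. The same argument for $(-\psi,-k)$ gives $|k|\le C\Lambda$.

Set $\mu:=\Lambda+\la\|\psi\|_\infty$ and $\psi_\pm:=\pm\psi-\Xi-\mu W$. By the previous bounds and~\eqref{bern},
\[
L\psi_\pm\ge\mu\,(c_0/W-C).
\]
In particular, $W\ge1/C$ at the minimum points of $\psi_\pm$. The functions $\varphi_\pm:=\psi_\pm-\min\psi_\pm+\mu$ thus satisfy $L\varphi_\pm\ge-C\varphi_\pm$ and $\min(\varphi_\pm/W)\le C\mu$. By Lemma~\ref{l:smp}, $\varphi_++\varphi_-\le C\mu$ at some point. But $\varphi_++\varphi_-\ge\osc\psi-C\mu$ everywhere. We conclude that
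\[\|\psi\|_\infty\le\osc\psi\le C(\Lambda+\la\|\psi\|_\infty),\]
and the last term is absorbed if $\la_0$ is small.
\end{Proofc}

We use this lemma in the following way. For $\la\ge0$, the map
\[(\psi,k)\mapsto(L\psi+\la W\psi-k,\ \psi(0)),\]
between the periodic spaces $C^{2,1/2}\times\R$ and $C^{0,1/2}\times\R$, is Fredholm of index zero. It is injective by the classical strong maximum principle. By the implicit function theorem, every smooth solution $(v,h)$ of~\eqref{R} belongs to a local smooth family of solutions, parametrized by $(p,\s)$, along which $\la$, $f$ and $v(0)$ are fixed.

Let $(\psi,k)$ be the derivative of this family with respect to $\s$, or with respect to $p$ along a unit vector $e\perp p$. Then $L\psi+\la W\psi-k$ is equal to, respectively,
\[
\frac{2\s}W\,\nu\cdot D\log W-\partial_\s H_\s-\la(v-f)\frac\s W\qquad\text{or}\qquad-2\langle D\log W,e\rangle_a-(\gamma\nu+b)\cdot e .
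\]
At an admissible solution both expressions are bounded by $C(1+|D\log W|_a)$, thanks to~\eqref{Hs},~\eqref{elem} and Lemma~\ref{l:grad}. Hence, if $\la\le\la_0$ and $\s\le1/(48KN)$, at every admissible solution we have
\begin{equation}\label{der}
\|D_{(p,\s)}v\|_\infty+|D_{(p,\s)}h|\le C\Lambda(\s).
\end{equation}

\begin{Proofc}{Proof of Theorem~\ref{thm:cde}}
We may assume $\s_0\le1/(48KN)$. Let $|p|=1$ and $\s\le\s_0$. Proposition~\ref{p:ex}, with $f=0$ and $\kappa=K$, gives an admissible solution $(v_\s(\cdot;p),h_\s(p))$ of~\eqref{R} with $\la=0$. We normalize it by $v_\s(0;p)=0$.

The difference of two smooth periodic solutions solves a linear uniformly elliptic equation with no zeroth order term and with a constant right-hand side. By the strong maximum principle, the normalized solution is therefore unique. Consequently it is smooth in $(p,\s)$ and satisfies~\eqref{der}.

Since $\int_0^\s\Lambda\le2\omega(\s)$, the functions $v_\s(\cdot;p)$ converge uniformly as $\s\to0^+$ to some $v(\cdot;p)$, and
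\[
\|v_\s(\cdot;p)-v(\cdot;p)\|_\infty+|h_\s(p)-\Ho(p)|\le C\omega(\s).
\]
The limit solves~\eqref{cell} by stability, and $\|Dv(\cdot;p)\|_\infty\le C$ by Lemma~\ref{l:grad}. For unit vectors $p\ne q$, we integrate~\eqref{der} along an arc of the sphere and get
\[
\|v(\cdot;p)-v(\cdot;q)\|_\infty+|\Ho(p)-\Ho(q)|\le C\omega(\s)+C\Lambda(\s)|p-q| .
\]
The choice $\s=\min\{|p-q|,\s_0\}$ gives the bound $C\omega(|p-q|)$.

For general $p\neq0$, set $v(\cdot;p):=|p|\,v(\cdot;p/|p|)$. Let $|q|\le|p|\le R$ and $d:=|p-q|>0$. By homogeneity, the left-hand side above is at most
\[C|p|\,\omega(2d/|p|)+Cd\le Cd\,\Lambda(2d/R)\le C_R\,\omega(d).\]

It remains to prove uniqueness, for which we may take $|p|=1$. Let $\tilde v$ be a continuous periodic solution with $\tilde v(0)=0$. Enlarge $K$ so that $\|\tilde v\|_\infty+1\le K$; this does not change $v_\s$. For $\kappa\in(0,1)$, choose a smooth periodic $f$ with $|f-\tilde v|\le\kappa$, and apply Proposition~\ref{p:ex} with $\chi^\pm=\tilde v$. The solution it provides differs from $v_\s(\cdot;p)$ by a constant. Hence $\|v_\s(\cdot;p)-\tilde v\|_\infty\le6\kappa+C\omega(\s)$ for small $\s$. Letting $\kappa,\s\to0^+$, we get $\tilde v=v(\cdot;p)$.
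\end{Proofc}

\begin{Proofc}{Proof of Proposition~\ref{p:ex}}
Fix $\la\in(0,\la_0]$ with $\la\|Df\|_\infty\le1$.

\smallskip
{\it Step 1: for $h=\Ho(p)$ and every $\s\in(0,1]$, problem~\eqref{R} has a smooth periodic solution $v^\s$.}
We use the method of continuity, replacing $(H,f)$ by $(sH,sf)$ for $s\in[0,1]$. For $s=0$ there is a constant solution, and $L+\la W$ is always invertible. So we only need a priori bounds.

Evaluating~\eqref{R} at the extrema of $v$ gives $\la\|v\|_\infty\le4K$. Hence Lemma~\ref{l:pt} applies. For the gradient we argue in the manner of Korevaar~\cite{Ko}. By~\eqref{div} and~\eqref{elem}, $|\cP v|\le C$. Let $k>0$. At a maximum point of $\log W+kv$, inequality~\eqref{log} with $\varphi=1$ gives $k^2|Dv|_a^2\le C(1+k)$. On the other hand, $|Dv|_a\ge\s|Dv|/W\ge\s/2$ wherever $W\ge4$. If $k$ is large in terms of $\s$, we thus have $W<4$ at the maximum point, and so $W\le4\exp(k\osc v)$ everywhere. The H\"older estimate for the gradient and the Schauder estimates~\cite[Chapters 13 and 6]{GT} bound the higher derivatives.

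\smallskip
{\it Step 2: $\limsup_{\s\to0^+}\|v^\s-f\|_\infty\le2\kappa$.}
The upper and lower half-relaxed limits $\overline v$ and $\underline v$ of $v^\s$ are bounded and periodic. They are respectively a subsolution and a supersolution of
\[
\la(v-f)|p+Dv|-\tr\left(A(p+Dv)D^2v\right)+H(y,p+Dv)=h .
\]
Set $\chi:=\chi^++\kappa\ge f$, and suppose that $m:=\max(\overline v-\chi)>0$. Let $(y,y')$ maximize
\[
\overline v(y)-\chi(y')+p\cdot(y-y')-j|y-y'|^4 .
\]
As $j\to\infty$ we have $|y-y'|\to0$, and so $\overline v(y)-f(y)\ge m/2$ for large $j$.

If $y=y'$, the quartic term has zero gradient and zero Hessian. The supersolution inequality then reads $0\ge h$, which is false. So $\zeta:=4j|y-y'|^2(y-y')\ne0$. The theorem on sums~\cite[Theorem 3.2]{CIL} provides matrices $X\le Y$ for which the two viscosity inequalities hold with $\zeta$ in place of $p+Dv$. Subtracting them gives $\la m|\zeta|/2\le K|\zeta||y-y'|$, which is false for large $j$.

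Hence $\overline v\le f+2\kappa$. The same argument for the subsolution $\chi^--\kappa\le f$ and the supersolution $\underline v$ gives $\underline v\ge f-2\kappa$.

\smallskip
{\it Step 3: continuation in $\s$.}
Fix $\s_0\le1/(48KN)$ so that $2C\omega(\s_0)\le1/(2K)$, where $C$ is the constant in~\eqref{der}. By Step 2 there is $\s_1<\min\{\la,\s_0\}$ with $\|v^{\s_1}-f\|_\infty\le2\kappa+\la$. Continue the solution $(v^{\s_1},\Ho(p))$ to $\s>\s_1$, keeping $p$ and $v(0)$ fixed. As long as it is admissible and $\s\le\s_0$, estimate~\eqref{der} gives
\begin{equation}\label{cont}
\|v-f\|_\infty\le2\kappa+\la+2C\omega(\s),\qquad|h-\Ho(p)|\le2C\omega(\s).
\end{equation}
These bounds imply~\eqref{adm} with strict inequalities. Moreover, by Lemma~\ref{l:grad} and elliptic regularity, the solutions are bounded in every $C^j$ while $\s$ stays away from $0$, uniformly in $\la$. So the continuation reaches $\s_0$. Finally, we fix $\s\in(0,\s_0]$ and let $\la\to0^+$ along a subsequence in~\eqref{R} and~\eqref{cont}.
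\end{Proofc}

\section{Rate of convergence for the level set equation}\label{sect:rate}

We keep $(A1)$-$(A2)$ and take $u_0$ bounded and Lipschitz continuous. From now on, constants may also depend on $\|Du_0\|_\infty$.

The comparison principle holds for~\eqref{homog} (see~\cite{GGIS,CM}). It also holds for~\eqref{eff}, since $\Ho$ is continuous. That is, a bounded subsolution stays below a bounded supersolution if a uniformly continuous function separates them at $t=0$. In particular, each problem has a unique bounded continuous solution, and $u$ is Lipschitz continuous in $(x,t)$ with constant $C$. Comparison with the functions $u_0(x_0)\pm C\left((\e^2+|x-x_0|^2)^{1/2}+t\right)$, truncated by constants, gives
\begin{equation}\label{layer}
|u^\e(x,t)-u_0(x)|\le C(\e+t).
\end{equation}

\begin{Theorem}\label{thm:hom}
Assume $(A1)$-$(A2)$, and let $u^\e$ and $u$ solve~\eqref{homog} and~\eqref{eff}. There is a constant $M$, depending only on $n$, $K$ and $\|Du_0\|_\infty$, such that
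\[
|u^\e(x,t)-u(x,t)|\le M(1+t)\left(\e\log(\mathrm e+1/\e)\right)^{1/2}\qquad\forall x\in\R^n,\ t\ge0,\ \e\in(0,1).
\]
In particular, this holds for $H=c(y)|\xi|$ with $c$ positive, periodic and Lipschitz, whenever $n=2$ or~\eqref{LS} is satisfied.
\end{Theorem}
\begin{Proofc}{Proof of Theorem~\ref{thm:hom}}
Set $\delta:=\sqrt\e\,\Lambda(\e)$, and note that $\e/\delta\le\sqrt\e\le\delta$. We shall bound $u^\e-u$ from above using only $(A1)$, the conclusions of Theorem~\ref{thm:cde} and the inequality $|\Ho(p)|\ge|p|/K$. These properties are preserved when $u^\e$, $u$, $H(y,\xi)$, $v(y;p)$, $\Ho(p)$ are replaced by $-u^\e$, $-u$, $-H(y,-\xi)$, $-v(y;-p)$, $-\Ho(-p)$. So the lower bound will follow as well.

The next lemma allows us to use a frozen corrector as a test function.

\begin{Lemma}\label{l:test}
Let $|p|\le R$, $|q|\le R\sqrt\e$ and $\alpha\in\R$. Set $U(x):=p\cdot x+\e v(x/\e;p)$ and $Q(x,t):=(|x-\hat x|^2+|t-\hat t|^2)/\delta$. Assume that
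\[
u^\e(x,t)-U(x)-q\cdot x-\alpha t-Q(x,t)
\]
attains its maximum over $\R^n\times[0,\infty)$ at $(\hat x,\hat t)$. Then $\hat t\le C_1\delta$ or $\alpha+\Ho(p)\le C_1\delta$, where $C_1$ depends only on $n$, $K$ and $R$.
\end{Lemma}
\begin{Proofc}{Proof of Lemma~\ref{l:test}}
If $p=0$ and $\hat t>0$, the subsolution inequality directly gives $\alpha\le2n\e/\delta+KR\sqrt\e$. So let $p\ne0$. Let $B\ge1$ be a constant to be chosen; the constants $C$ in this proof do not depend on it. Define
\[
\mu:=B\sqrt\e,\qquad r:=\frac{B\e\mu}{|p|},\qquad\phi(w):=\frac{\mu r}2\left(\mathrm e^{|w|^2/r^2}-1\right),
\]
and
\[
\Psi(x,t,x'):=u^\e(x,t)-U(x')-q\cdot x-\alpha t-2Q(x,t)-\phi(x-x').
\]
The Lipschitz constant of $U$ is at most $C|p|$. Hence
\begin{equation}\label{Psi}
\Psi(x,t,x')-\Psi(\hat x,\hat t,\hat x)\le C|p||x-x'|-\phi(x-x')-Q(x,t),
\end{equation}
and $\Psi$ attains its maximum at some point $(x,t,x')$. Set $w:=x-x'$, $\rho:=|w|/r$ and
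\[
\xi:=D\phi(w)=\mu\,\mathrm e^{\rho^2}\frac wr,\qquad Z:=D^2\phi(w)=\frac\mu r\,\mathrm e^{\rho^2}\left(I+2\,\frac{w\otimes w}{r^2}\right).
\]
Maximality in $x'$ gives $|\xi|=\mu\rho\,\mathrm e^{\rho^2}\le C|p|$, and so $\rho\le C\Lambda(\e)$. By~\eqref{Psi}, $Q(x,t)\le CB\e\mu\rho\le C\mu^2\delta$. This means that
\[
|x-\hat x|+|t-\hat t|\le C\mu\delta .
\]
If $t=0$, then $\hat t\le CB\delta$ and we are done. So assume $t>0$.

The vector $\xi_1:=\xi+q+4(x-\hat x)/\delta$ satisfies $|\xi_1-\xi|\le C\mu$. We apply the theorem on sums~\cite[Theorem 3.2]{CIL}, together with the equations satisfied by $u^\e$ and $U$. Since $Z$ is positive definite, we obtain symmetric matrices $X$, $Y$ such that
\begin{gather}
X\zeta\cdot\zeta-Y\zeta'\cdot\zeta'\le2Z(\zeta-\zeta')\cdot(\zeta-\zeta')\qquad\forall\zeta,\zeta'\in\R^n,\label{XY}\\
\alpha-\e\tr(A_1X)+H(x/\e,\xi_1)\le C\mu,\qquad-\e\tr(A_2Y)+H(x'/\e,\xi)\ge\Ho(p).\label{visc}
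\end{gather}
Here $A_1=A(\xi_1)$ and $A_2=A(\xi)$, with our convention when a gradient vanishes. Let $\Sigma_i$ be the nonnegative square root of $A_i$. For a nonzero gradient $A_i$ is a projection, so that $\Sigma_i=A_i$. Therefore
\[
\Sigma_2w=0,\qquad|\Sigma_1-\Sigma_2|\le C\min\{1,\mu/|\xi|\}\le\frac{C\mathrm e^{-\rho^2}}{1+\rho}.
\]

Let $\tau:=\mathrm e^{-\rho^2}\operatorname{sign}\Ho(p)$. In~\eqref{XY}, take for $\zeta$ and $\zeta'$ the corresponding columns of $\Sigma_1$ and $(1+\tau)\Sigma_2$, and sum over the columns. We get
\begin{align*}
\e\tr(A_1X)-(1+\tau)^2\e\tr(A_2Y)&\le C\,\frac{\e\mu}r\,\mathrm e^{\rho^2}\left(\tau^2+(1+\rho^2)|\Sigma_1-\Sigma_2|^2\right)\\
&\le C|\tau||p|/B .
\end{align*}
Combining this with~\eqref{visc}, we obtain
\[
\alpha+(1+\tau)^2\Ho(p)\le(1+\tau)^2H(x'/\e,\xi)-H(x/\e,\xi_1)+C\mu+C|\tau||p|/B .
\]
Since $|\tau|\le1$, the sign of $\tau$ ensures that $(1+\tau)^2\Ho(p)\ge\Ho(p)+|\tau||p|/K$. By $(A1)$, the difference of the two terms containing $H$ is at most
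\[
3K|\tau||\xi|+K|\xi||w|/\e+C\mu\le3K\mu\rho+CB\mu\rho+C\mu\le CB^2\delta .
\]
Thus $\alpha+\Ho(p)\le CB^2\delta+|\tau||p|\,(C/B-1/K)$. We conclude by choosing $B=CK$.
\end{Proofc}

We return to the theorem. For $E\ge1$ and $\kappa\in(0,\sqrt\e)$ we use the auxiliary function of~\cite{QSTY}, in the form
\begin{multline*}
\Phi(x,t,z,s,p):=u^\e(x,t)-u(z,s)-\e v\left(\frac x\e;p\right)\\
-\frac{|x-z|^2+|x-z-\delta p|^2+|t-s|^2}{2\delta}-E\delta t-\kappa\sqrt{1+|z|^2}.
\end{multline*}
Since $|v(\cdot;p)|\le C|p|$, it attains its maximum at some point $(\hat x,\hat t,\hat z,\hat s,\hat p)$. The constants below do not depend on $E$ and $\kappa$.

Set $\hat q:=(\hat x-\hat z)/\delta-\hat p$. As $u$ is Lipschitz continuous, maximality in $z$ and $s$ gives $|\hat p+2\hat q|\le C$ and $|\hat t-\hat s|\le C\delta$. Replacing $\hat p$ by $\hat p+\hat q$ does not increase $\Phi$, so
\[
\delta|\hat q|^2\le2\e\,\|v(\cdot;\hat p+\hat q)-v(\cdot;\hat p)\|_\infty .
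\]
The right-hand side is at most $C\e(1+|\hat q|)$, whence $|\hat p|+|\hat q|\le C$. Theorem~\ref{thm:cde} now gives $\delta|\hat q|^2\le C\e\,\omega(|\hat q|)$. Either $|\hat q|\le\e$ or $\Lambda(|\hat q|)\le\Lambda(\e)$. In both cases
\[
|\hat q|\le C\sqrt\e .
\]

If $\hat s>0$, the supersolution inequality for $u$ and Theorem~\ref{thm:cde} give
\[
\frac{\hat t-\hat s}\delta+\Ho(\hat p)\ge-C\omega(2|\hat q|+\kappa)\ge-C\delta .
\]
On the other hand, freezing $(\hat z,\hat s,\hat p)$, we see that the hypothesis of Lemma~\ref{l:test} holds with $p=\hat p$, $q=2\hat q$ and $\alpha=E\delta+(\hat t-\hat s)/\delta$. Consequently, if $\hat s>0$ and $\hat t>C_1\delta$, then $E\le C+C_1$.

Fix $E>C+C_1$. Then $\hat s=0$ or $\hat t\le C_1\delta$, and so $\hat t+\hat s\le C\delta$. Since $|\hat x-\hat z|\le C\delta$, estimate~\eqref{layer} shows that $\max\Phi\le C\delta$. Evaluating $\Phi$ at $(x,t,x,t,0)$ and letting $\kappa\to0^+$, we obtain $u^\e(x,t)-u(x,t)\le(C+Et)\delta$.
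\end{Proofc}

\section{Optimality of the order of convergence}\label{sect:opt}

In this Section $H(y,\xi)=c(y_1)|\xi|$, with $c$ smooth, positive and periodic. Such an $H$ satisfies $(A2)$ in every dimension. Indeed, after a rotation that fixes the first axis, $p$ lies in the $(y_1,y_2)$-plane. One then takes the planar functions $\chi^\pm$ of~\cite{CM}, constant in the other variables.

\begin{Theorem}\label{thm:opt}
For every $n\ge2$ and $\theta>1/2$, there are a smooth positive periodic function $c=c(y_1)$ and a bounded Lipschitz datum $u_0$ such that
\[
\limsup_{\e\to0^+}\ \e^{-\theta}\,\|u^\e(\cdot,1)-u(\cdot,1)\|_\infty=+\infty .
\]
\end{Theorem}

We first build a medium for which a level curve of $\Ho$ is flat to high order at one point.

\begin{Lemma}\label{l:flat}
Let $k\ge3$ be an integer. There are a smooth positive $1$-periodic function $c$, a constant $h>0$ and linearly independent vectors $p^0,e\in\R^2$, with $p^0_2\ne0$, for which the equation
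\begin{equation}\label{lam}
-\tr\left(A(DU)D^2U\right)+c(y_1)|DU|=h\qquad\text{in }\R^2
\end{equation}
has a smooth family of solutions $U_s(y)=p(s)\cdot y+v(y_1,s)$, defined for small $|s|$, with $v$ $1$-periodic in $y_1$ and $p(s)=p^0+se+O(|s|^{k+1})$.
\end{Lemma}
\begin{Proofc}{Proof of Lemma~\ref{l:flat}}
Any period $T$ will do, because $U(Ty)/T$ solves~\eqref{lam} with $Tc(Ty_1)$ and $Th$ in place of $c$ and $h$.

For $\kappa>0$, let $J(\kappa)\in\R^{k-1}$ be the vector of the derivatives of orders $2,\dots,k$ of $r\mapsto(1+\kappa^2r^4)^{-1}$ at $r=1$. By a change of variable, the integral
\[\int_0^\infty\left(1-\frac1{1+\kappa^2r^4}\right)\kappa^{-3/2}\,d\kappa\]
is a constant multiple of $r$. Hence $\int_0^\infty J(\kappa)\kappa^{-3/2}d\kappa=0$. The components of $J$ are linearly independent, since they are rational functions of $\kappa^2$ with poles of distinct orders at $-1$. So every nonzero linear form takes both signs on $\{J(\kappa)\mid\kappa\in\mathbb Q,\ \kappa>0\}$, and $0$ is interior to the convex hull of this set. We can thus choose finitely many distinct positive rationals $\kappa_j$ and weights $w_j^0>0$ such that
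\begin{equation}\label{span}
\sum_jw_j^0J(\kappa_j)=0\qquad\text{and}\qquad\text{the vectors $J(\kappa_j)$ span }\R^{k-1}.
\end{equation}

For $w$ near $w^0$, let $g(y_1):=\sum_j\sqrt{2w_j}\cos(\kappa_jy_1)$. These functions have a common period $T$. For small $\delta,m>0$, take $c:=m(1+\delta g)$ and $h:=m$. For $r$ near $1$, we look for a solution with
\[
DU=\left(\frac{\sqrt{1-mr^2V^2}}V,\ \sqrt m\,r\right),\qquad V=V(y_1)>0 .
\]
Then $|DU|=1/V$, and~\eqref{lam} becomes
\begin{equation}\label{ode}
r^2VV'=(V-1-\delta g)\sqrt{1-mr^2V^2}.
\end{equation}
At $\delta=m=0$ this equation has the solution $V=1$, and the linearization $r^2\frac d{dy_1}-1$ is invertible on $T$-periodic functions. So, for $(\delta,m)$ near $(0,0)$, it has a $T$-periodic solution that is smooth in $(y_1,\delta,m,r,w)$. Let $p_1$ be the mean of $\partial_1U$.

For $m=0$, equation~\eqref{ode} shows that $V$ has mean $1$, and that $V=1+\delta V_1+O(\delta^2)$ with $r^2V_1'=V_1-g$. The mean of $1/V$ is then $1+\delta^2\operatorname{mean}(V_1^2)+O(\delta^3)$. Now choose $m=\delta^3$. It follows that $\delta^{-2}(p_1-1)$ is smooth in $(\delta,r,w)$ up to $\delta=0$, where it equals
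\[\operatorname{mean}(V_1^2)=\sum_j\frac{w_j}{1+\kappa_j^2r^4}.\]
By~\eqref{span} and the implicit function theorem, for small $\delta>0$ there is $w$ near $w^0$ such that $\partial_r^ip_1=0$ at $r=1$ for $2\le i\le k$. The statement follows with $r=1+s$. The vectors $p^0=(1+O(\delta^2),\sqrt m)$ and $e=(O(\delta^2),\sqrt m)$ are linearly independent for small $\delta$.
\end{Proofc}

\begin{Proofc}{Proof of Theorem~\ref{thm:opt}}
Fix $k\ge3$ with $1/2+1/k<\theta$, and take the medium of Lemma~\ref{l:flat}. We regard its solutions as functions on $\R^n$. Constants may now depend on this medium. Using the smooth functions $v(\cdot,s)$ as test functions for $\chi^\pm$, we see that $\Ho(p(s))=h$. By Theorem~\ref{thm:cde},
\begin{equation}\label{flat}
\Ho(p^0+se)=h+O(|s|^k).
\end{equation}
We shall show that~\eqref{homog} damps small oscillations in the direction $e$, while~\eqref{eff} almost preserves them.

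Let $L_0$ be the linearization of~\eqref{lam} at $U_0$. Set $z:=e\cdot y$, $\psi:=\partial_sv(\cdot,0)$ and $\varphi:=z+\psi$. Then $L_0\varphi=0$ and $L_0(\varphi^2/2)=-A(DU_0)D\varphi\cdot D\varphi$.

On functions of $y_1$, the operator $L_0$ is uniformly elliptic because $p^0_2\neq0$. It has periodic coefficients and no zeroth order term. By the Fredholm alternative there is a smooth periodic $\tilde\chi(y_1)$ with
\[L_0\tilde\chi=A(DU_0)D\varphi\cdot D\varphi-d,\]
where $d$ is the average of $A(DU_0)D\varphi\cdot D\varphi$ against a positive density. If $d$ were zero, $D\varphi$ would be parallel to $DU_0$ everywhere. The ratio would be the constant $e_2/p_2^0$, and averaging would make $e$ parallel to $p^0$. Hence $d>0$. With $\chi:=\tilde\chi+\psi^2/2$ we have
\begin{equation}\label{second}
L_0\left(z^2/2+z\psi+\chi\right)=-d .
\end{equation}

Set $\eta:=\e^{1/k}$ and $\phi(z,t):=\eta\,\e^{-1/2}\exp(-d\e t)\cos(\sqrt\e\,z)$, so that $\phi_t=d\phi_{zz}$. Define
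\[
\tilde U(y,t):=p^0\cdot y-ht+\phi+v(y_1,\phi_z)+\phi_{zz}\,\chi(y_1).
\]
Write $s=\phi_z=O(\eta)$, and let $\mathbf i$ be the first coordinate vector. Note that $\phi_{zz}=O(\eta\sqrt\e)$. Up to errors $O(\e+\eta^2\sqrt\e)$, we have
\begin{align*}
\partial_t\tilde U&=-h+\phi_t,\qquad\qquad D\tilde U=DU_s+\phi_{zz}\left(\psi e+\chi'\mathbf i\right),\\
D^2\tilde U&=D^2U_s+\phi_{zz}\left(e\otimes e+\psi'(e\otimes\mathbf i+\mathbf i\otimes e)+\chi''\,\mathbf i\otimes\mathbf i\right),
\end{align*}
where the derivatives of $U_s$ are taken at fixed $s$. The two brackets are the gradient and the Hessian of $z^2/2+z\psi+\chi$, minus $zD\varphi$ and $zD^2\varphi$ respectively. The gradients stay away from $0$, so we can apply Taylor's formula. Using~\eqref{lam},~\eqref{second} and $L_0\varphi=0$, we get
\begin{align*}
\partial_t\tilde U-\tr\left(A(D\tilde U)D^2\tilde U\right)+c|D\tilde U|&=\phi_t-d\phi_{zz}+O(\e+\eta^2\sqrt\e)\\
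&=O(\e+\eta^2\sqrt\e).
\end{align*}
As the equation is geometric, the bounded function $\arctan(\e\tilde U(x/\e,t/\e))$ solves the equation in~\eqref{homog} up to an error of the same order.

Consider the data
\[
u_0^\e(x):=\arctan\left(p^0\cdot x+\eta\sqrt\e\cos(e\cdot x/\sqrt\e)\right),
\]
which are bounded and Lipschitz continuous uniformly in $\e$. By~\eqref{flat}, the function $\arctan(p^0\cdot x-ht+\eta\sqrt\e\cos(e\cdot x/\sqrt\e))$ solves the equation in~\eqref{eff} up to $O(\e)$. Let $x^*$ satisfy $p^0\cdot x^*=h$ and $e\cdot x^*=0$. By the comparison principle, the solutions with datum $u_0^\e$ satisfy
\[
u^\e(x^*,1)=\mathrm e^{-d}\eta\sqrt\e+O(\e+\eta^2\sqrt\e),\qquad u(x^*,1)=\eta\sqrt\e+O(\e).
\]
For small $\e$, these values differ by more than $\frac12(1-\mathrm e^{-d})\,\e^{1/2+1/k}$.

It remains to merge these data into a single one. Take a sequence of small $\e_j\to0$ and balls $B(x_j,R_j)$ at mutual distance at least $1$, with $x_j\in\e_j\Z^n$. Set $u_0:=u_0^{\e_j}(\cdot-x_j)$ on the $j$-th ball. Extend $u_0$ to $\R^n$, with bounds on $\|u_0\|_\infty$ and $\|Du_0\|_\infty$ that do not depend on the balls.

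Fix $j$. By~\eqref{layer}, stability and comparison, as $R_j\to\infty$ the values of $u^{\e_j}$ and $u$ at $(x_j+x^*,1)$ converge to those computed above. The convergence is uniform over all data that obey these bounds and have the prescribed values on the $j$-th ball. We can therefore choose each $R_j$ so large that the difference is still at least $\frac14(1-\mathrm e^{-d})\,\e_j^{1/2+1/k}$.
\end{Proofc}

\begin{Remc}{Example}
For anisotropic forcings the lower bound $\sqrt\e$ itself occurs, by the same mechanism as in the examples of~\cite{QSTY}. Let $H(\xi)=\max_i|\xi_i|$, which satisfies $(A1)$-$(A2)$ with $\chi^\pm=0$, and let $u_0=\arctan(x_n+|x_1|)$. Then $u=\arctan(x_n+|x_1|-t)$.

Let $w(x_1,t)$ solve $\partial_tw=\frac\e2\partial_{11}w$ with $w(x_1,0)=|x_1|$. Since $w$ is convex in $x_1$ and $|\partial_1w|\le1$, the function $\arctan(x_n+w-t)$ is a subsolution of~\eqref{homog}. At $x=(0,\dots,0,1)$ we obtain
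\[
u^\e(x,1)-u(x,1)\ge\arctan\sqrt{2\e/\pi}\qquad\forall\e\in(0,1).
\]
Under $(A1)$-$(A2)$, the estimate of Theorem~\ref{thm:hom} is thus sharp up to the factor $|\log\e|^{1/2}$.
\end{Remc}

\end{document}
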